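# The equivalence problem for erasing pattern languages is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every finite alphabet with at least two letters, it is undecidable whether two patterns generate the same erasing pattern language. This remains true when one pattern is fixed and the other arises from it by inserting occurrences of three new variables. Over $k$ letters, the variable frequency at which the problem becomes undecidable is $\Theta(k)$. The same construction shows that erasing pattern languages are not learnable in the limit over any such alphabet, and it refutes the Ohlebusch–Ukkonen conjecture for all remaining finite alphabet sizes.

## 1. Introduction

Let $\Sigma$ be an alphabet of *terminals* and $X$ a disjoint infinite set of *variables*. A *pattern* is a nonempty word over $\Sigma\cup X$. All morphisms in this paper fix the terminals. A *substitution* is a morphism $(\Sigma\cup X)^*\to\Sigma^*$; it may send variables to the empty word $\varepsilon$. The *erasing pattern language* of $\alpha$ is
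$$L(\alpha)=\{h(\alpha): h\text{ is a substitution}\}.$$
We write $\alpha(\varepsilon)$ for $\alpha$ with all variables deleted. The *frequency* of $\alpha$ is the largest number of occurrences of any one variable. A *factor* is a contiguous subword.

The *equivalence problem* asks whether $L(\alpha)=L(\beta)$ for given patterns $\alpha,\beta$.

### Previous results

The question whether equivalence is decidable goes back to Jiang et al. [8, 9] in the 1990s. In October 2026, Jansen et al. [7] described it as the most significant open problem among decision problems for patterns. The following was known.

- **Decidable cases.** Equivalence is decidable over unary and infinite alphabets, for terminal-free patterns, and when two letters of $\Sigma$ occur in neither pattern (see [4, 9, 15]). Patterns of frequency 1 generate regular languages, so their equivalence is also decidable.
- **Related undecidable problems.** Inclusion is undecidable [9], even over each fixed finite alphabet with at least two letters [5] and with boundedly many variables [2]. Nowotka and Wiedenhöft showed that equivalence is undecidable if patterns are extended by regular constraints [13] or length constraints [14].
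- **The Ohlebusch–Ukkonen conjecture** [15] says that, for $|\Sigma|\ge3$, two patterns are equivalent exactly when each is a morphic image of the other. Reidenbach [17] refuted it for $|\Sigma|\in\{3,4\}$.
- **Learning.** Erasing pattern languages are learnable in the limit from positive data over unary and infinite alphabets [11]. Reidenbach proved that they are not learnable for $|\Sigma|\in\{2,3,4\}$, and left larger finite alphabets open [16, 18]. See [12] for a recent account.

### New results

Throughout, $\Sigma$ is finite, $k=|\Sigma|\ge2$, and $a,b\in\Sigma$ are distinct.

**Theorem 1.** *The equivalence problem for erasing pattern languages over $\Sigma$ is $\Pi^0_1$-complete, and hence undecidable. Moreover, there are a fixed pattern $\pi$ and three variables not occurring in $\pi$ for which the following problem is $\Pi^0_1$-complete: given a pattern $\tau$ obtained by inserting occurrences of these variables into $\pi$, is $L(\tau)=L(\pi)$?*

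**Theorem 2.** *There is an absolute constant $C$ such that equivalence of patterns of frequency at most $m$ over $k$ letters is*

1. *in NP if $m\le k/2-1$;*
2. *$\Pi^0_1$-complete if $m\ge4k+C$.*

**Theorem 3.** *The erasing pattern languages over $\Sigma$ are not learnable in the limit from positive data, even by a noncomputable learner.*

Theorem 3 is new for every $k\ge5$. Section 6 gives further consequences, including the failure of the Ohlebusch–Ukkonen conjecture for every $k\ge5$.

### Method and credit

Our setting resembles one in Gao's work on teaching patterns [6, Lemmas 18 and 19], which builds on [18]. Gao compares a pattern $\pi$ with the patterns $\tau$ obtained by shuffling fresh variables into it. The inclusion $L(\pi)\subseteq L(\tau)$ is then automatic. Over an infinite alphabet, and for $\pi$ of minimal length, equality holds exactly when the inserted variables can be absorbed by their neighbours.

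We show that over a finite alphabet, absorption can be made to depend on the *values* of the inserted variables, through any finite disjunction of suitable tests. As in Reidenbach's examples [17, 18], this is possible because a terminal can be matched inside the value of a variable. The main new device is a chain of variables that lets any one successful test absorb the insertion.

We then use one test for each way in which an encoded computation can be wrong, as in the undecidability proofs for inclusion [2, 5, 9].

## 2. The absorption lemma

### Tuples

For words $\alpha_1,\dots,\alpha_r$ over $\Sigma\cup X$, put
$$\langle\alpha_1,\dots,\alpha_r\rangle=\alpha_1a\,\alpha_2a\cdots\alpha_ra\;\alpha_1b\,\alpha_2b\cdots\alpha_rb .$$
This is a version of the standard device for combining word equations. It commutes with substitutions.

It is also injective on $r$-tuples of terminal words. Indeed, the two halves have equal length and differ exactly at the $r$ separator positions, so these positions can be recovered. Hence, for substitutions $h$ and $\sigma$,
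$$h(\langle\alpha_1,\dots,\alpha_r\rangle)=\sigma(\langle\beta_1,\dots,\beta_r\rangle)\iff h(\alpha_i)=\sigma(\beta_i)\text{ for all }i. \tag{1}$$
We call the entries of a tuple its *rows*.

### Tests

Fix a finite set $Y$ of variables with a distinguished element $t$. An *assignment* is a map $\sigma:Y\to\Sigma^*$, extended to $Y^*$ as a morphism.

Call a pattern $P$ *admissible* if, for some ordering $\{c,f\}=\{a,b\}$ and some $j\ge0$, it begins with the terminal word $cf^jc$ and ends with the terminal $c$.

There are two kinds of *tests*. In both, $S\in Y^*$.

- A *letter test* $(c,S)$, with $c\in\Sigma$, *fires* under $\sigma$ if $c$ occurs in $\sigma(S)$. Its *colour* is $b$ if $c=a$, and $a$ otherwise.
- A *pattern test* $(P,S)$, with $P$ admissible, *fires* under $\sigma$ if $\sigma(S)$ has a factor in $L(P)$. Its *colour* is the letter $f$ above.

An assignment *survives* a list of tests if $\sigma(t)\ne\varepsilon$ and no test fires.

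**Lemma 4 (absorption).** *From a finite list of tests one can compute a pattern $\tau$ with the following properties, where $\pi$ denotes $\tau$ with the variables of $Y$ deleted.*

**(A)** *If $\sigma$ is a substitution whose restriction to $Y$ does not survive, then $\sigma(\tau)\in L(\pi)$.*

**(B)** *Let $\sigma$ be a surviving assignment such that $\sigma(t)$ neither begins nor ends with $b$. Then $\sigma$ extends to a substitution such that every substitution $h$ with $h(\tau)=\sigma(\tau)$ satisfies $h(t)=\sigma(t)$. In particular, $\sigma(\tau)\notin L(\pi)$.*

**(C)** *The pattern $\pi$ depends only on the list of first components of the tests.*

**Construction.** The tests $(a,\varepsilon)$ and $(b,\varepsilon)$ never fire and have different colours. By inserting copies of them, we may assume that the colours $f_1,\dots,f_s$ of the tests alternate and that $f_s=a$.

Write the $i$-th test as $(c_i,S_i)$ if it is a letter test, and as $(P_i,S_i)$ with $P_i=c_iP_i'$ if it is a pattern test. In both cases $c_i\ne f_i$. Rename the variables of the $P_i$ so that no two of these patterns share a variable and none uses a variable of $Y$.

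Take new variables $u_i,z_i,x_i$ for $1\le i\le s$, and let $u_0$ denote the terminal $f_1$. Each symbol $\ast$ below is a *wildcard*: a new variable used at that one place in the list of rows. Let $\tau$ be the tuple of the following rows, in a fixed order.

| Name | Present for | Row |
|---|---|---|
| root | | $\ast\;u_s\,t\,u_s\;\ast$ |
| link $i$ | every $i$ | $\ast\;u_{i-1}\,u_i\,z_i\;\ast$ |
| switch $i$ | every $i$ | $\ast\;z_i$ |
| test row $i$ | letter test $i$ | $\ast\;c_i\,z_i\,S_i\,x_i$ |
| guard | letter test $i$ | $\ast\;S_i\,x_i$ |
| test row $i$ | pattern test $i$ | $\ast\;c_i\,z_i\,P_i'\;\ast\;S_i$ |
| guard | pattern test $i$, each variable $y$ of $P_i$ | $\ast\;y\;\ast\;S_i$ |

The pattern $\pi$ is obtained by deleting $t$ from the root and deleting all the $S_i$. This proves (C).

Informally, a firing test $j$ allows $z_j$ to be erased. This allows $u_j,\dots,u_s$ to be erased, after which the wildcards of the root absorb $t$.

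**Proof of (A).** Every row of $\pi$ has the form $\ast\gamma\ast$ or $\ast\gamma$, where $\gamma$ contains no wildcard. Say that a substitution $h$ *fits* the row if $h(\gamma)$ is a factor, respectively a suffix, of the $\sigma$-image of the corresponding row of $\tau$.

If $h$ fits every row, then its values on the wildcards can be chosen independently so that $h(\pi)=\sigma(\tau)$. It therefore suffices to find such an $h$.

Start with $h(x_i)=\sigma(S_ix_i)$ for each letter test $i$, and let $h$ agree with $\sigma$ on the other variables. This $h$ fits every row except possibly the root. If $\sigma(t)=\varepsilon$, it fits the root too, and we are done.

Otherwise some test $j$ fires. Modify $h$ by setting
$$h(z_j)=\varepsilon,\qquad h(u_j)=h(u_{j+1})=\dots=h(u_s)=\varepsilon .$$
In the root and in switch $j$, the word $h(\gamma)$ is now empty. In link $j$ it is $\sigma(u_{j-1})$, and in link $i>j$ it is $\sigma(z_i)$. So $h$ fits all these rows.

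The only other row affected is test row $j$. We make one more modification, to variables that occur only in this row and its guards.

- If $j$ is a letter test, write $\sigma(S_j)=v\,c_j\,v'$ and set $h(x_j)=v'\sigma(x_j)$. Both $h(c_jz_jx_j)$ and $h(x_j)$ are then suffixes of $\sigma(S_jx_j)$.
- If $j$ is a pattern test, redefine $h$ on the variables of $P_j$ so that $h(P_j)$ is a factor of $\sigma(S_j)$. Then $h(c_jz_jP'_j)=h(P_j)$ is a factor of $\sigma(S_j)$, and so is $h(y)$ for every variable $y$ of $P_j$.

In either case $h$ fits test row $j$ and its guards, and hence every row. ∎

**Proof of (B).** Choose an integer $N>|\sigma(t)|$ such that
$$N>|P_i|\cdot\max(1,|\sigma(S_i)|)\quad\text{for every pattern test }i.$$
Extend $\sigma$ by
$$\sigma(z_i)=f_i\quad(1\le i\le s),\qquad \sigma(u_i)=f_{i+1}\quad(1\le i<s),\qquad \sigma(u_s)=b^N .$$
For each pattern test $i$, send the second wildcard of test row $i$ to $f_i^N$. Send all remaining variables outside $Y$ to $\varepsilon$.

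Suppose $h(\tau)=\sigma(\tau)$. By (1), every row has the same image under $h$ as under $\sigma$.

*Step 1: $h(z_i)=f_i$ for every $i$.* Switch $i$ has image $f_i$, so $h(z_i)\in\{\varepsilon,f_i\}$. Suppose that $h(z_i)=\varepsilon$, and drop the index $i$.

First consider a letter test. Its test row has image $cf\sigma(S)$. Since $f\neq c$ and the test does not fire, $c$ occurs in this word only at the first position. Hence $h(Sx)=f\sigma(S)$. But the guard has image $\sigma(S)$, so $|h(Sx)|\le|\sigma(S)|$. This is a contradiction.

Now consider a pattern test. Every guard has image $\sigma(S)$, so $|h(y)|\le|\sigma(S)|$ for every variable $y$ of $P$. Thus $|h(P)|<N$. Since $h(z)=\varepsilon$, the word $h(P)$ occurs in the image of the test row, which is
$$cfP'(\varepsilon)\;\,f^N\;\sigma(S).$$
The word $h(P)$ begins and ends with $c$, so this occurrence neither starts nor ends in the displayed block $f^N$. It is too short to contain that block. It does not lie in $\sigma(S)$, because the test does not fire. So it lies in $cfP'(\varepsilon)$.

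The word $cfP'(\varepsilon)$ has exactly as many letters $c$ as $P(\varepsilon)$, and $h(P)$ has at least that many. The occurrence therefore includes every $c$ of $cfP'(\varepsilon)$, so it is a prefix. But for some $j$, the word $h(P)$ begins with $cf^jc$, whereas $cfP'(\varepsilon)$ begins with $cf^{j+1}$. This is again a contradiction.

*Step 2: $h(u_i)=\sigma(u_i)$ for $0\le i\le s$.* This is trivial for the terminal $u_0$. Let $i\ge1$, and assume $h(u_{i-1})=\sigma(u_{i-1})=f_i$.

Link $i$ has image $f_i\,\sigma(u_i)\,f_i$. By Step 1, this word has the factor $f_i\,h(u_i)\,f_i$. Since the colours alternate and $f_s=a$, the letter $f_i$ does not occur in $\sigma(u_i)$. Hence $h(u_i)=\sigma(u_i)$.

*Step 3: $h(t)=\sigma(t)$.* The root has image $b^N\sigma(t)b^N$. By Step 2, this word has the factor $b^Nh(t)b^N$. The word $\sigma(t)$ is nonempty, is shorter than $N$, and neither begins nor ends with $b$. So $b^N$ occurs in $b^N\sigma(t)b^N$ only as a prefix and as a suffix. Hence $h(t)=\sigma(t)$.

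Finally, every word of $L(\pi)$ has the form $h(\tau)$ with $h(t)=\varepsilon$. Since $\sigma(t)\ne\varepsilon$, we get $\sigma(\tau)\notin L(\pi)$. ∎

## 3. Undecidability

### An iteration problem

We use the standard prime encoding of register machines, due to Minsky [10] and Conway [3].

**Lemma 5.** *There are integers $M\ge4$ and $\lambda_i\ge1$, $\mu_i\ge0$ $(0\le i<M)$ such that*
$$g(Mq+i)=\lambda_iq+\mu_i$$
*defines a map of the positive integers into themselves, and the set*
$$H=\{n\ge2: g^j(n)=1\text{ for some }j\}$$
*is $\Sigma^0_1$-complete.*

*Proof.* Fix a deterministic register machine, with increment and test-and-decrement instructions, whose halting set is $\Sigma_1^0$-complete [10]. We may assume that it has a single halting state, different from its initial state, and that it clears its registers before halting.

Assign distinct primes $\rho_j$ to the registers $j$ and $p_e$ to the nonhalting states $e$. Put $p_e=1$ for the halting state. Encode state $e$ with register contents $(n_j)$ by the number $p_e\prod_j\rho_j^{n_j}$. Let $M$ be the product of all these primes.

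The residue $i$ of a code modulo $M$ determines the state and the set of nonzero registers. One step therefore multiplies the code by a positive fraction $A_i/B_i$ depending only on $i$. Here $B_i=p_e\rho_j$ if register $j$ is decremented, and $B_i=p_e$ otherwise. Since $B_i$ divides both $M$ and the code, it divides $i$. For residues not arising from nonhalting configurations, put $A_i=B_i=1$.

Set $\lambda_i=A_iM/B_i$ and $\mu_i=A_ii/B_i$. The machine halts exactly when the code of its initial configuration lies in $H$. Clearly $H$ is recursively enumerable. ∎

### Describing orbits by forbidden factors

Let $\mathcal F$ be the finite set consisting of $bbb$, $aba$, and the following patterns in the variables $y,y'$, for $0\le i<M$:
$$
\begin{aligned}
&bb\;y^Ma^i\;bb\;y^{\lambda_i}a^{\mu_i+1}y'\;b, &&&&\text{(F1)}\\
&bb\;y^Ma^i\;bb\;y^{\lambda_i}a^{r}\;b &&(0\le r<\mu_i),&&\text{(F2)}\\
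&bb\;y^M(y')^Ma^{M+i}\;bb\;y^{\lambda_i}a^{r}\;b &&(0\le r<\lambda_i).&&\text{(F3)}
\end{aligned}
$$
All members of $\mathcal F$ are admissible, and $\mathcal F$ does not depend on $k$. A word *avoids* $\mathcal F$ if it has no factor in $L(P)$ for any $P\in\mathcal F$. Put
$$W_n(v)=bb\,a^n\,b\,v\,b\,a\,bb .$$

**Lemma 6.** *Let $n\ge2$. Then $n\in H$ if and only if $W_n(v)$ avoids $\mathcal F$ for some $v\in\{a,b\}^*$.*

*Proof.* Suppose $W_n(v)$ avoids $\mathcal F$. It contains neither $bbb$ nor $aba$, so it has the form
$$bb\,a^{n_0}\,bb\,a^{n_1}\,bb\cdots bb\,a^{n_T}\,bb, \tag{2}$$
with all $n_j\ge1$, $n_0=n$ and $n_T=1$.

Let $j<T$ and write $n_j=Mq+i$ with $0\le i<M$. If $n_{j+1}\ne g(n_j)$, then the factor $bb\,a^{n_j}bb\,a^{n_{j+1}}b$ is an instance of a member of $\mathcal F$:

- If $n_{j+1}>g(n_j)$, use (F1) with $y\mapsto a^q$ and $y'\mapsto a^{n_{j+1}-g(n_j)-1}$.
- If $\lambda_iq\le n_{j+1}<g(n_j)$, use (F2) with $y\mapsto a^q$ and $r=n_{j+1}-\lambda_iq$.
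- If $n_{j+1}<\lambda_iq$, write $n_{j+1}=\lambda_iq'+r$ with $0\le r<\lambda_i$. Then $q'<q$. Use (F3) with $y\mapsto a^{q'}$ and $y'\mapsto a^{q-q'-1}$.

Hence $n_{j+1}=g(n_j)$ for all $j<T$, and $n\in H$.

Conversely, let $n\in H$, and let $n_0,\dots,n_T$ be the orbit of $n$ up to its first visit to $1$. These numbers are pairwise distinct, and $T\ge1$. Let $W$ be the word (2). It has the form $W_n(v)$ and contains neither $bbb$ nor $aba$.

We claim that if $u^4$ is a factor of $W$, then $u\in a^*$. Suppose $u$ contains $b$. It also contains $a$, because $bbb$ does not occur in $W$. So $u^3$ has a factor $ba^eb$ with $e\ge1$. This factor occurs at two different positions in $u^4$, contradicting the distinctness of the $n_j$.

Now suppose $h(P)$ is a factor of $W$, where $P$ has type (F1), (F2) or (F3). Since $M\ge4$, the claim gives $h(y)=a^q$ for some $q\ge0$. In case (F3) it also gives $h(y')=a^{q'}$ for some $q'\ge0$.

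Thus $h(P)$ begins with a word $bb\,a^e\,bb$, followed by at least one more letter. This word is one of the displayed blocks $bb\,a^{n_j}bb$ in (2), with $j<T$. Reading the rest of $h(P)$ gives:

- in case (F1), $n_j=Mq+i$ and $n_{j+1}\ge\lambda_iq+\mu_i+1>g(n_j)$;
- in case (F2), $n_j=Mq+i$ and $n_{j+1}=\lambda_iq+r<g(n_j)$;
- in case (F3), $n_j=M(q+q'+1)+i$ and $n_{j+1}=\lambda_iq+r<\lambda_i(q+1)\le g(n_j)$.

Each case contradicts $n_{j+1}=g(n_j)$. So $W$ avoids $\mathcal F$. ∎

### The reduction

The second component of a test cannot contain terminals. We therefore use tests to force certain variables to act as terminals.

Let $n\ge2$ and $\ell\ge2$. Take $Y=\{t_1,\dots,t_\ell,w\}$, with distinguished variable $t=t_1$. Put $d_j=a$ for odd $j$ and $d_j=b$ for even $j$. Obtain $\widehat W_n\in Y^*$ from $W_n(w)$ by replacing each occurrence of a terminal $d$ by some $t_j$ with $d_j=d$.

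Use the following tests.

| | Test | Range |
|---|---|---|
| (T1) | $(c,\ t_j)$ | $1\le j\le\ell$, $c\in\Sigma\setminus\{d_j\}$ |
| (T2) | $(d_jd_j,\ t_j)$ | $1\le j\le\ell$ |
| (T3) | $(d_jd_j,\ t_jt_{j+1}t_j)$ | $1\le j<\ell$ |
| (T4) | $(c,\ w)$ | $c\in\Sigma\setminus\{a,b\}$ |
| (T5) | $(P,\ \widehat W_n)$ | $P\in\mathcal F$ |

Let $\tau$ and $\pi$ be the patterns given by Lemma 4.

**Lemma 7.** *$L(\tau)=L(\pi)$ if and only if $n\notin H$.*

*Proof.* Suppose an assignment $\sigma$ survives. By (T1) and (T2), $\sigma(t_j)\in\{\varepsilon,d_j\}$ for all $j$. Survival includes $\sigma(t_1)\neq\varepsilon$, so (T3) and induction give $\sigma(t_j)=d_j$ for all $j$. By (T4), $\sigma(w)\in\{a,b\}^*$. By (T5), the word $\sigma(\widehat W_n)=W_n(\sigma(w))$ avoids $\mathcal F$. Lemma 6 now gives $n\in H$.

So if $n\notin H$, no assignment survives, and Lemma 4(A) gives $L(\tau)\subseteq L(\pi)$. The reverse inclusion follows by erasing the variables of $Y$.

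If $n\in H$, take $v$ from Lemma 6. The assignment $t_j\mapsto d_j$, $w\mapsto v$ survives and sends $t$ to $a$. By Lemma 4(B), $L(\tau)\ne L(\pi)$. ∎

**Proof of Theorem 1.** Membership in a pattern language is decidable, so equivalence is in $\Pi_1^0$. Lemma 7 reduces the complement of $H$ to equivalence.

Take $\ell=2$, so that $|Y|=3$. The first components of the tests do not depend on $n$. By Lemma 4(C), neither does $\pi$. ∎

## 4. The frequency threshold

**Proof of Theorem 2(2).** The word $W_n(w)$ has $n+7$ occurrences of terminals. Take $\ell=2(n+7)$, and choose $\widehat W_n$ so that no variable occurs in it twice. We count occurrences of variables in the list of rows.

The second component of a letter test appears in two rows. The second component of a pattern test appears in one row, plus one row for each variable of its pattern. Members of $\mathcal F$ have at most two variables.

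Counting the root and then (T1), (T2), (T3) and (T5), each $t_j$ occurs at most
$$1+2(k-1)+1+3+3|\mathcal F|=2k+3+3|\mathcal F|$$
times. The variable $w$ occurs at most $2(k-2)+3|\mathcal F|$ times. A variable of $P_i$ occurs at most $|P_i|+1$ times. Every other variable occurs at most three times.

Forming the tuple doubles these counts. Hence $\tau$ and $\pi$ have frequency at most $4k+C$, where
$$C=6+6|\mathcal F|+2\max_{P\in\mathcal F}|P| .$$
Lemma 7 completes the proof. ∎

For part (1), bounded frequency lets us choose letters separately for each variable, in the spirit of Gao's colouring argument [6, Theorem 11]. We combine this with the classical decoding argument behind the known decidable cases [4, 9, 15].

**Lemma 8.** *Let $\alpha$ have frequency at most $m$, where $k\ge2m+2$. If $\alpha(\varepsilon)=\beta(\varepsilon)$ and $L(\alpha)\subseteq L(\beta)$, then $\varphi(\beta)=\alpha$ for some morphism $\varphi$.*

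*Proof.* Write
$$\alpha=\alpha_0c_1\alpha_1\cdots c_r\alpha_r,\qquad \beta=\beta_0c_1\beta_1\cdots c_r\beta_r,$$
with $c_i\in\Sigma$ and $\alpha_i,\beta_i\in X^*$. A variable $x$ of $\alpha$ occurs in at most $m$ blocks $\alpha_i$, and at most $2m$ letters border these blocks. Choose distinct letters $a_x,b_x$ that border none of them.

Choose pairwise disjoint sets $E_x$, each consisting of $|\beta|$ integers that are at least $3$. Define
$$\sigma(x)=\prod_{e\in E_x}a_x\,b_x^{\,e}\,a_x ,$$
with the product in increasing order. Call the resulting occurrences of the words $a_xb_x^ea_x$ in $\sigma(\alpha)$ *segments*. They are pairwise disjoint. Since $L(\alpha)\subseteq L(\beta)$, there is a substitution $h$ with $h(\beta)=\sigma(\alpha)$.

Let $p_i$ and $p_i'$ be the positions in this word of the $i$-th terminal of $\alpha$ and of $\beta$, respectively. The letter $c_i$ does not occur in $\sigma(\alpha_{i-1})$, so induction from the left gives $p_i'\ge p_i$. It does not occur in $\sigma(\alpha_i)$ either, so induction from the right gives $p_i'\le p_i$. Hence
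$$h(\beta_i)=\sigma(\alpha_i)\quad\text{for all }i.$$

There are at most $|\beta|-1$ boundaries between the $h$-images of consecutive symbols of $\beta$, and each splits at most one segment. So for each $x$ there is an $e(x)\in E_x$ such that no segment with exponent $e(x)$ is split. Put $s_x=a_xb_x^{e(x)}a_x$.

In $\sigma(\alpha_i)$, the maximal runs of one letter that have length at least $3$ are exactly the middle parts of the segments. So the occurrences of $s_x$ in $\sigma(\alpha_i)$ are exactly the segments with exponent $e(x)$. There is one for each occurrence of $x$ in $\alpha_i$.

For a variable $y$ of $\beta$, define $\varphi(y)$ by reading $h(y)$ from left to right and writing $x$ for each occurrence of a word $s_x$. Reading $\sigma(\alpha_i)$ in this way gives $\alpha_i$. Since none of these occurrences is split, reading the same word as $h(\beta_i)$ gives $\varphi(\beta_i)$. Hence $\varphi(\beta)=\alpha$. ∎

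**Proof of Theorem 2(1).** The word $\alpha(\varepsilon)$ is the unique shortest word of $L(\alpha)$. So equivalent patterns satisfy $\alpha(\varepsilon)=\beta(\varepsilon)$, and by Lemma 8 each is a morphic image of the other.

Conversely, $\varphi(\beta)=\alpha$ always implies $L(\alpha)\subseteq L(\beta)$. The two morphisms therefore form a certificate of equivalence that can be checked in polynomial time. ∎

## 5. Non-learnability

A *telltale* for a language $L$ in a class $\mathcal L$ is a finite set $T\subseteq L$ such that no $L'\in\mathcal L$ satisfies $T\subseteq L'\subsetneq L$. If an indexed family is learnable in the limit from positive data, by any learner, then each of its members has a telltale ([1]; see also [12]).

We exhibit a pattern language with no telltale. Besides Lemma 4, the proof uses Reidenbach's passe-partout construction [16] and a count of cuts as in [6, proof of Theorem 20(ii)].

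**Proof of Theorem 3.** Let $Y=\{t\}$. Apply Lemma 4 to the tests
$$(c,t)\quad\text{for }c\in\Sigma\setminus\{a,b\},\qquad (P,t^4)\quad\text{for }P\in\{aaaa,\ bbbb,\ aba,\ bab\},$$
obtaining $\tau$ and $\pi$. Let $V$ be the set of words $v$ for which the assignment $t\mapsto v$ survives. We need two facts about $V$.

First, every $v\in V$ is a word over $\{a,b\}$ in which both letters occur at least twice. If one letter were missing, $v^4$ would contain $aaaa$ or $bbbb$. If both occurred, but one only once, $v^4$ would contain $aba$ or $bab$.

Second, put $B=abba$ and $D=abbba$. No word of $\{B,D\}^+$ contains any of the four forbidden factors. This set is closed under taking fourth powers, so $\{B,D\}^+\subseteq V$.

Now let $T\subseteq L(\tau)$ be finite. For each word of $T$, choose a substitution that generates it from $\tau$. Let $V_0\subseteq V$ be a nonempty finite set containing every value of $t$ under these substitutions that lies in $V$.

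For $v\in V_0$, take two new variables $y_v,y'_v$, and obtain $\gamma_v$ from $v$ by replacing $a$ with $y_v$ and $b$ with $y_v'$. Let $\gamma$ be the concatenation of the $\gamma_v$. Then $V_0\cup\{\varepsilon\}\subseteq L(\gamma)$, and every variable of $\gamma$ occurs at least twice.

Obtain $\tau'$ from $\tau$ by replacing every $t$ with $\gamma$. Then
$$L(\tau')=\{h(\tau): h(t)\in L(\gamma)\}. \tag{3}$$
In particular, $L(\pi)\subseteq L(\tau')\subseteq L(\tau)$. A word of $T$ whose chosen substitution survives lies in $L(\tau')$ by (3). Every other word of $T$ lies in $L(\pi)$ by Lemma 4(A). Hence $T\subseteq L(\tau')$.

It remains to show that $L(\tau')\ne L(\tau)$. Let $r=|\gamma|$ and
$$v^\circ=(DBD)(DB^2D)\cdots(DB^rD)\in V .$$
Each word $DB^iD$ with $1\le i\le r$ occurs only once in $v^\circ$. Indeed, an occurrence requires consecutive maximal $b$-runs of lengths $3,2,\dots,2,3$, with exactly $i$ twos.

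Suppose $h(\gamma)=v^\circ$. There are at most $r-1$ boundaries between images of consecutive symbols of $\gamma$. So one of the $r$ displayed factors lies inside the image of a single occurrence of a variable. That variable occurs at least twice, so the factor occurs at least twice in $v^\circ$, a contradiction. Thus $v^\circ\notin L(\gamma)$.

The word $v^\circ$ begins and ends with $a$. By Lemma 4(B), some word of $L(\tau)$ is generated from $\tau$ only by substitutions with $h(t)=v^\circ$. By (3), this word is not in $L(\tau')$. So $T$ is not a telltale for $L(\tau)$. ∎

Together with the known unary and infinite cases, Theorems 1 and 3 settle both questions for every alphabet. Equivalence is decidable, and the class is learnable in the limit, exactly when the alphabet is unary or infinite.

## 6. Further consequences

**Corollary 9.** *Over every finite alphabet $\Sigma$ with at least two letters, the following hold.*

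1. *There are equivalent patterns $\pi,\tau$ that become inequivalent when one letter is added to $\Sigma$. No morphism maps $\pi$ to $\tau$. Thus the Ohlebusch–Ukkonen conjecture fails for every finite alphabet to which it applies.*
2. *It is undecidable whether deleting all occurrences of one given variable changes the language of a given pattern.*
3. *No algorithm computes, for every pattern, a shortest equivalent pattern.*

*Proof.* (1) Apply Lemma 4 with $Y=\{t\}$ and the tests $(c,t)$ for all $c\in\Sigma$. No assignment over $\Sigma$ survives, so $L(\tau)=L(\pi)$.

Over $\Sigma\cup\{d\}$, with $d$ a new letter, the same list of tests produces the same patterns. Now $t\mapsto d$ survives, so $L(\tau)\not\subseteq L(\pi)$ over this alphabet by Lemma 4(B). A morphism from $\pi$ to $\tau$ would give that inclusion over every alphabet.

(2) Take $\tau,\pi$ from Lemma 7, and let $\tau^-$ be $\tau$ with $t$ deleted. Lemma 4(A) gives $L(\tau^-)\subseteq L(\pi)$, and the reverse inclusion is clear. So $L(\tau)=L(\tau^-)$ if and only if $n\notin H$.

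(3) Let $\pi$ be the fixed pattern of Theorem 1. Up to renaming variables, the patterns of length at most $|\pi|$ that are equivalent to $\pi$ form a fixed finite list. Given a minimisation algorithm, we could decide whether $L(\tau)=L(\pi)$ by minimising $\tau$ and consulting this list. This contradicts Theorem 1. ∎

Jansen et al. [7, Proposition 7] give many-one reductions from equivalence of erasing pattern languages to equivalence of erasing *relational* pattern languages under each of the subsequence, star and reversal relations. By Theorem 1, these three problems are undecidable as well.
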